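\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\pdet}{{\det}'}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}

\title{Determinant Approximation Fails for Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove L\"uck's determinant approximation conjecture for free groups. The element $1-a-b$ of the group ring of the free group on $a,b$ has Fuglede--Kadison determinant $2/\sqrt3$. We construct a chain of finite-index normal subgroups, with trivial intersection, along which its normalized determinants tend to $1$. The same holds in every finitely generated residually finite group that maps onto this free group. As an application, we give a free-by-cyclic group with nonzero $L^2$-torsion whose torsion homology grows subexponentially along such a chain. Thus L\"uck's conjecture that $L^2$-torsion computes torsion growth fails for a finite aspherical $2$-complex.

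The proof refines any finite quotient to one in which $a+b$ is nilpotent on almost all of the regular representation. The refinement comes from weighting the edges of a Cayley graph by sixth roots of unity, depending on time, so that all long directed paths cancel.
\end{abstract}

\section{Introduction}

The Fuglede--Kadison determinant appears in the entropy of algebraic actions \cite{Den,LT}, the enumeration of spanning trees \cite{Lyo}, and the definition of $L^2$-torsion \cite{Lbook}. Let $G$ be a countable group and $f=\sum_g f(g)g\in\ZZ G$. Then $f$ acts on $\ell^2(G)$ by
\begin{equation}\label{eq:action}
 (fv)(q)=\sum_g f(g)\,v(qg).
\end{equation}
If $\nu_f$ is the spectral measure of $(f^*f)^{1/2}$ at $\delta_1$, the determinant is given by
\[
 \log{\det}_G f=\int_{(0,\infty)}\log x\,\nu_f(dx).
\]
For a finite quotient $Q$ of $G$, formula \eqref{eq:action} defines an integer matrix $f_Q$ acting on $\CC^Q$. We write $\pdet$ for the product of the nonzero singular values of a matrix.

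Let $G_1\supseteq G_2\supseteq\cdots$ be finite-index normal subgroups of $G$ with trivial intersection. The singular value distributions of $f_{G/G_i}$ converge weakly to $\nu_f$, and L\"uck proved that their masses at zero converge too \cite{L94}. His \emph{determinant approximation conjecture} (see \cite[Question 13.52]{Lbook} and \cite{Lsurvey}) asserts that
\begin{equation}\label{eq:conj}
 \lim_{i\to\infty}\frac{\log\pdet f_{G/G_i}}{[G:G_i]}=\log{\det}_G f,
\end{equation}
and likewise for matrices over $\ZZ G$.

Semicontinuity of the logarithm shows that the upper limit on the left is at most the right side. Equality holds for $G=\ZZ$, by a Diophantine argument \cite{Sch}, \cite[Lemma 13.53]{Lbook}, although it fails there for complex coefficients \cite[Example 13.69]{Lbook}. Equality also holds when $f$ is invertible in $\ell^1(G)$ \cite{DS} and when $f$ is a graph Laplacian \cite{Lyo}. For $\ZZ^n$ there is a version with an upper limit over all finite-index subgroups \cite{Le14}. In a group with complicated amenable subgroups, one can look for counterexamples by computing inside those subgroups, and we claim no priority for the failure of \eqref{eq:conj} over general groups. In a free group, however, every amenable subgroup is cyclic and so satisfies the conjecture. To our knowledge, the case of free groups was open.

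Much of the interest in \eqref{eq:conj} comes from homology. Let $X$ be a finite complex with fundamental group $G$ whose $L^2$-Betti numbers vanish, and let $X_i$ be the cover corresponding to $G_i$. L\"uck conjectured \cite[Conjecture 1.11(3)]{L13} that the $L^2$-torsion of the universal cover satisfies
\begin{equation}\label{eq:torsconj}
 \rho^{(2)}(\widetilde X)=\lim_{i\to\infty}\sum_{p}(-1)^p\,\frac{\log|\tors H_p(X_i;\ZZ)|}{[G:G_i]}.
\end{equation}
For hyperbolic $3$-manifolds this predicts that torsion grows at rate $\mathrm{Vol}/6\pi$ (compare \cite{BV}), and L\^e proved the upper bound \cite{Le18}. Both sides of \eqref{eq:torsconj} are known to vanish for many groups \cite{L13,ABFG}, including free-by-cyclic groups with polynomially growing monodromy \cite{Clay,AHK}. Avramidi, Okun, and Schreve \cite{AOS} disproved a related conjecture, which concerns each degree separately rather than the alternating sum.

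We show that \eqref{eq:conj} fails for the free group of rank two and an element with three terms (Theorem \ref{thm:main}). The left side is $0$, the least value that integer matrices allow. We deduce that \eqref{eq:torsconj} fails for the classifying space of an explicit free-by-cyclic group (Theorem \ref{thm:torsion}).

The mechanism can be seen in the operator $1-2S$, where $S$ is the shift. On a cycle of length $n$ its determinant is $1-2^n$. If one edge is cut, then $S$ becomes nilpotent and the determinant becomes $1$, although the singular value distribution barely changes. We cannot cut a Cayley graph, since all its vertices look alike. But the regular representation of a wreath product splits into copies of a fixed graph with independent random phases on the edges. If the graph is a long cylinder, then almost every copy contains any prescribed finite pattern of phases. It is therefore enough to find one pattern that acts as a cut.

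Splitting an operator on a wreath product into finite blocks is a familiar technique \cite{DSch}, and Grabowski used it to produce many very small eigenvalues \cite{Gra}. In those works the operator is designed for the group. Here the operator is fixed, and the cross-section of the cylinder is an arbitrary finite quotient of the free group. Our main step is to show that a cutting pattern exists for every cross-section. We do this by a descent in the Eisenstein integers, modeled on Ducci's game of iterated differences \cite{CM}.

\section{Statement of the results}

Let $F_d$ be the free group on $a_1,\dots,a_d$, and let $[d]=\{1,\dots,d\}$. Formula \eqref{eq:action} defines $f_Q$ for any homomorphism from $G$ to a finite group $Q$, surjective or not. Set
\[
 \ld(f,Q)=\frac{\log\pdet f_Q}{|Q|},\qquad
 \nul(f,Q)=\frac{\dim\ker f_Q}{|Q|}.
\]
If $Q'$ is the image of $G$, then $f_Q$ is a direct sum of copies of $f_{Q'}$, one for each coset $qQ'$. Hence both quantities depend only on the kernel of the homomorphism. Moreover,
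\begin{equation}\label{eq:integral}
 \ld(f,Q)\ge0,
\end{equation}
because $(\pdet f_Q)^2$ is, up to sign, a nonzero coefficient of the characteristic polynomial of the integer matrix $f_Q^{\mathsf T}f_Q$.

\begin{dfn}[Cofinal chain]
A cofinal chain in $G$ is a sequence $G_1\supseteq G_2\supseteq\cdots$ of finite-index normal subgroups such that every finite-index subgroup of $G$ contains some $G_i$.
\end{dfn}

In a residually finite group, a cofinal chain has trivial intersection, so \eqref{eq:conj} and \eqref{eq:torsconj} apply to it.

\begin{thm}\label{thm:main}
Let $G$ be finitely generated and residually finite, and let $d\ge2$. Suppose that a homomorphism $r:G\to F_d$ sends $g_1,\dots,g_d\in G$ to $a_1,\dots,a_d$. For $z\in\ZZ$, put
\[
 f_z=1-z(g_1+\dots+g_d).
\]
There is a cofinal chain $(G_i)$ such that, for every $z\in\ZZ$,
\begin{equation}\label{eq:main}
 \ld(f_z,G/G_i)\longrightarrow0,\qquad
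 \nul(f_z,G/G_i)\log[G:G_i]\longrightarrow0.
\end{equation}
On the other hand,
\begin{equation}\label{eq:FK}
 {\det}_G f_{\pm1}=\frac{d^{\,d/2}}{(d+1)^{(d-1)/2}}>1.
\end{equation}
In particular, \eqref{eq:conj} fails for $G$.
\end{thm}

Besides $F_d$ itself, the theorem covers the fundamental groups of closed orientable surfaces of genus at least two, and all non-abelian right-angled Artin groups. For $G=F_d$ it is a statement about regular graphs.

\begin{cor}\label{cor:graphs}
For every $d\ge2$ there are connected $(d+1)$-regular graphs with $n_i$ vertices, girth tending to infinity, and adjacency matrices $A_i$ satisfying $\pdet A_i=e^{o(n_i)}$. Their limiting spectral measure $\mu$, that of the $(d+1)$-regular tree, has $\int\log|x|\,\mu(dx)>0$.
\end{cor}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
Form a graph $\mathcal T$ on $F_d\times\{0,1\}$ by joining $(g,0)$ to $(g,1)$ and to each $(ga_j,1)$. Contracting the edges of the first kind gives the Cayley graph of $F_d$, so $\mathcal T$ is the $(d+1)$-regular tree. Its adjacency operator is
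\begin{equation}\label{eq:tree}
 A=\begin{pmatrix}0&f_{-1}\\ f_{-1}^*&0\end{pmatrix},\qquad f_{-1}=1+a_1+\dots+a_d.
\end{equation}
Take the quotients $G_i\backslash\mathcal T$, with $(G_i)$ from Theorem \ref{thm:main}. Their girth tends to infinity, since the $G_i$ are normal, nested, and have trivial intersection. We have $n_i^{-1}\log\pdet A_i=\ld(f_{-1},F_d/G_i)$ and $\int\log|x|\,\mu(dx)=\log\det_{F_d}f_{-1}$. Now apply \eqref{eq:main} and \eqref{eq:FK}.
\end{proof}

The conjecture cannot be repaired by changing the right side of \eqref{eq:conj}, even if we assume that the finite matrices are invertible.

\begin{prop}\label{prop:nolimit}
Let $f=1-2a_1-2a_2\in\ZZ F_2$. Then $f_Q$ is invertible for every finite quotient $Q$, and there is a cofinal chain with
\[
 \liminf_{i\to\infty}\ld(f,F_2/G_i)=0,\qquad
 \limsup_{i\to\infty}\ld(f,F_2/G_i)\ge\log2.
\]
\end{prop}

Our application to homology is the following. We write $\rho^{(2)}(G)$ for the $L^2$-torsion of the universal cover of a finite classifying space.

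\begin{thm}\label{thm:torsion}
Let $\varphi$ be the automorphism of the free group $F(a,b,x,y)$ given by
\[
 a\mapsto a,\qquad b\mapsto b,\qquad x\mapsto y,\qquad y\mapsto axa^{-1}\,byb^{-1},
\]
and let $G=F(a,b,x,y)\rtimes_\varphi\ZZ$. Then $G$ is residually finite, has a finite $2$-dimensional classifying space, and has vanishing $L^2$-Betti numbers. Its $L^2$-torsion is
\begin{equation}\label{eq:rho}
 \rho^{(2)}(G)=-\log\frac2{\sqrt3}.
\end{equation}
Nevertheless, there is a cofinal chain $(G_i)$ with
\begin{equation}\label{eq:notorsion}
 \frac{\log|\tors H_1(G_i;\ZZ)|}{[G:G_i]}\longrightarrow0.
\end{equation}
\end{thm}

The homology of a $2$-complex has torsion only in degree one, so this contradicts \eqref{eq:torsconj}.

\begin{rmk}
Our finite quotients have large cyclic quotients, so their Cayley graphs are not expanders. We do not settle either conjecture for expanding chains, and we do not settle \eqref{eq:torsconj} for $3$-manifolds.
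\end{rmk}

\section{Consequences of refining a finite quotient}

\subsection{The determinant on the tree}

The value \eqref{eq:FK} is known \cite{BA}. We include a short derivation, which writes the log-determinant as a vertex term minus an edge term, as in \cite{BBGSS} and \cite[Proposition 4.1]{McK}.

\begin{lemma}\label{lem:FK}
In the setting of Theorem \ref{thm:main}, the operators $f_{\pm1}$ are injective on $\ell^2(G)$, and \eqref{eq:FK} holds.
\end{lemma}

\begin{proof}
The $g_j$ freely generate a subgroup, and $\ell^2(G)$ splits over its cosets. We may therefore assume $G=F_d$ and $g_j=a_j$. Multiplication by the character $a_j\mapsto-1$ fixes $\delta_1$ and conjugates $f_1$ to $f_{-1}$, so we only consider $\nu=\nu_{f_{-1}}$.

The spectral measure of the operator $A$ in \eqref{eq:tree} at a vertex $o$ is symmetric, and $\nu$ is its image under $x\mapsto|x|$. For $\eta>0$, the Schur complement formula gives
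\[
 \int\frac{\eta}{\eta^2+x^2}\,\nu(dx)
 =\langle\delta_o,(\eta+\mathrm iA)^{-1}\delta_o\rangle
 =\frac1{\eta+(d+1)h},
 \qquad h=\frac1{\eta+dh}.
\]
Here $h=h(\eta)>0$ is the corresponding resolvent entry at the root of the $d$-ary tree. Put
\[
 \Phi(\eta)=\log\bigl(\eta+(d+1)h\bigr)-\frac{d+1}2\log(1+h^2).
\]
Since $\eta+(d+1)h=h+h^{-1}$, the two terms of $\Phi'$ that contain $h'$ cancel. Thus $\Phi'=1/(\eta+(d+1)h)$, which is also the derivative of $\frac12\int\log(\eta^2+x^2)\,\nu(dx)$. These two functions of $\eta$ are both $\log\eta+o(1)$ at infinity, so they coincide.

As $\eta\downarrow0$ we have $h\to d^{-1/2}$, and monotone convergence gives
\[
 \int_{[0,\infty)}\log x\,\nu(dx)=\frac d2\log d-\frac{d-1}2\log(d+1).
\]
This is finite, so $\nu(\{0\})=0$, and injectivity follows by translation invariance. It is positive because $(1+1/d)^{d-1}<d$ for $d\ge2$.
\end{proof}

\subsection{Construction of the chains}

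All of our results rest on one proposition, which we prove in Section \ref{sec:nilpotent}.

\begin{prop}\label{prop:key}
Let $d\ge2$, and let $\pi:F_d\to Q$ be a homomorphism to a finite group. There are constants $c,C>0$ and, for each $N\ge1$, a homomorphism $\psi_N:F_d\to\Gamma_N$ to a finite group with
\[
 \ker\psi_N\subseteq\ker\pi,\qquad \log|\Gamma_N|\le CN,
\]
such that for every $z\in\ZZ$ the element $f_z=1-z(a_1+\dots+a_d)$ satisfies
\begin{equation}\label{eq:key}
 \ld(f_z,\Gamma_N)\le e^{-cN}\log(1+d|z|),\qquad
 \nul(f_z,\Gamma_N)\le e^{-cN}.
\end{equation}
\end{prop}

We take it for granted in the rest of this section.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:FK}, only \eqref{eq:main} remains. Let $L$ be a finite-index normal subgroup of $G$, and let $\varepsilon>0$. We claim that there is a finite-index normal subgroup $L'\subseteq L$ of $G$ such that, for all $z\in\ZZ$,
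\begin{equation}\label{eq:step}
 \ld(f_z,G/L')\le\varepsilon\log(1+d|z|),\qquad
 \nul(f_z,G/L')\log[G:L']\le\varepsilon.
\end{equation}

Define $\sigma:F_d\to G$ by $\sigma(a_j)=g_j$, so that $r\circ\sigma$ is the identity. Apply Proposition \ref{prop:key} to the composition of $\sigma$ with $G\to G/L$, and set
\[
 L_N=L\cap\ker(\psi_N\circ r).
\]
Then
\[
 \sigma^{-1}(L_N)=\sigma^{-1}(L)\cap\ker\psi_N=\ker\psi_N.
\]
The homomorphisms $F_d\to G/L_N$ and $F_d\to\Gamma_N$ therefore have the same kernel. Hence \eqref{eq:key} holds with $G/L_N$ in place of $\Gamma_N$. Also $\log[G:L_N]\le\log[G:L]+CN$. So $L'=L_N$ satisfies \eqref{eq:step} once $N$ is large.

Since $G$ is finitely generated, its finite-index normal subgroups can be listed as $K_1,K_2,\dots$. Put $G_0=G$, and let $G_i$ be the subgroup given by the claim for $L=G_{i-1}\cap K_i$ and $\varepsilon=1/i$. This chain is cofinal, and \eqref{eq:main} follows from \eqref{eq:step} and \eqref{eq:integral}.
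\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nolimit}]
Each $f_Q$ is congruent to the identity modulo $2$, so its determinant is odd.

Given a finite quotient $Q$, map $F_2$ to $Q\times\ZZ/N$ by $a_1\mapsto(a_1,1)$ and $a_2\mapsto(a_2,0)$. Decomposing over the characters of $\ZZ/N$ gives
\[
 \ld(f,Q\times\ZZ/N)=\frac1{N|Q|}\sum_{\zeta^N=1}\log|p(\zeta)|,
 \qquad p(w)=\det\bigl(I-2w(a_1)_Q-2(a_2)_Q\bigr).
\]
The polynomial $p$ has integer coefficients and leading coefficient $\pm2^{|Q|}$. By the invertibility just noted, it vanishes at no root of unity. For such a polynomial, the case $G=\ZZ$ of \eqref{eq:conj} \cite[Lemma 13.53]{Lbook} states that
\[
 \frac1N\sum_{\zeta^N=1}\log|p(\zeta)|\longrightarrow\int_0^1\log|p(e^{2\pi\mathrm i\theta})|\,d\theta.
\]
By Jensen's formula the integral is at least $|Q|\log2$. Thus every finite-index normal subgroup contains another one, $L'$, with $\ld(f,F_2/L')\ge\log2-\varepsilon$. Build the chain as in the previous proof, using this refinement at even steps and \eqref{eq:step} at odd steps.
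\end{proof}

\subsection{The $L^2$-torsion of the mapping torus}

In this subsection and the next, $G$ is the group of Theorem \ref{thm:torsion}. The image of $\varphi$ contains $a,b,y$, and hence $x$. A surjective endomorphism of a finitely generated free group is injective, so $\varphi$ is indeed an automorphism. The group $G$ is residually finite, being a split extension of a finitely generated residually finite group by $\ZZ$.

The mapping torus of $\varphi$ on a wedge of four circles is aspherical. It is the complex of the presentation with generators $t,a,b,x,y$ and relations $tst^{-1}=\varphi(s)$ for $s\in\{a,b,x,y\}$. Eliminating $y=txt^{-1}$ does not change the homotopy type. So the complex $X$ of the presentation
\begin{equation}\label{eq:presentation}
 G=\bigl\langle\,t,a,b,x\ \bigm|\ ta=at,\ \ tb=bt,\ \ t^2xt^{-2}=axa^{-1}\,btxt^{-1}b^{-1}\,\bigr\rangle
\end{equation}
is a classifying space for $G$.

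Let $Y\subset X$ consist of the edges $t,a,b$ and the first two $2$-cells. It is the product of a figure eight and a circle, and its fundamental group $F(a,b)\times\langle t\rangle$ embeds in $G$. Outside $Y$ there is one edge and one $2$-cell. In the universal cover, the boundary map between them is right multiplication by the Fox derivative of the last relation with respect to $x$. This derivative is
\begin{equation}\label{eq:fox}
 t^2-a-axa^{-1}bt=t^2f,
\end{equation}
where
\[
 f=1-g_1-g_2,\qquad g_1=t^{-2}a,\qquad g_2=t^{-2}axa^{-1}bt.
\]
The assignment $a\mapsto a_1$, $b\mapsto a_2$, $t\mapsto1$, $x\mapsto1$ respects the relations in \eqref{eq:presentation}. It defines $r:G\to F_2$ with $r(g_j)=a_j$. Therefore Theorem \ref{thm:main} applies, with $d=2$ and $f=f_1$.

\begin{lemma}\label{lem:rho}
The $L^2$-Betti numbers of $G$ vanish, and \eqref{eq:rho} holds.
\end{lemma}

\begin{proof}
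Call a finite based free $\ZZ G$-chain complex \emph{admissible} if its $L^2$-Betti numbers vanish and its boundary maps have positive Fuglede--Kadison determinant. Its $L^2$-torsion is then $-\sum_p(-1)^p\log\det_G\partial_p$. We use two standard facts \cite[Theorems 3.35 and 3.93]{Lbook}. First, if a subcomplex spanned by part of the basis and the corresponding quotient are admissible, then so is the whole complex, and its torsion is the sum of theirs. Second, the universal cover of the product of a finite connected complex with a circle is admissible with torsion zero, and this persists under induction to a larger group.

Apply these to the preimage of $Y$ in $\widetilde X$. The quotient complex has a single boundary map, from degree two to degree one, given by \eqref{eq:fox}. Since $t^2$ acts unitarily, Lemma \ref{lem:FK} shows that this complex is admissible with torsion $-\log\det_Gf=-\log(2/\sqrt3)$.
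\end{proof}

\subsection{Torsion in finite covers}

The matrix $f_Q$ may be singular, and its kernel can contribute torsion. We control this with covolumes. For a subgroup $\Lambda\subseteq\ZZ^n$, let $\vol\Lambda$ be its covolume in its real span $\RR\Lambda$, with $\vol\{0\}=1$. The square of $\vol\Lambda$ is a positive integer Gram determinant, so $\vol\Lambda\ge1$. The next estimate is standard, and is proved in Appendix \ref{sec:deferred}.

\begin{lemma}\label{lem:lattice}
Let $\Lambda\subseteq\ZZ^n$ be a subgroup, and let $B:\RR\Lambda\to\RR^m$ be linear with $B\Lambda\subseteq\ZZ^m$. Then
\[
 |\tors(\ZZ^m/B\Lambda)|\cdot\vol(\Lambda\cap\ker B)\le\pdet B\cdot\vol\Lambda.
\]
\end{lemma}

\begin{lemma}\label{lem:torsbound}
Let $K$ be a normal subgroup of $G$ of finite index $n$, and let $Q=G/K$. Then
\[
 \frac1n\log|\tors H_1(K;\ZZ)|\le\ld(f,Q)+\nul(f,Q)\log(18n).
\]
\end{lemma}

\begin{proof}
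Let $X_K$ be the cover corresponding to $K$, and let $Y_K$ be the preimage of $Y$. The vertex set is $Q$, and for each generator $s$ there is an edge $(q,s)$ from $q$ to $qs$. For $p=1,2$ we have $C_p(X_K)=C_p(Y_K)\oplus\ZZ^Q$, and
\[
 \partial_2(u,v)=(\partial_2u+Ev,\ Jv).
\]
By \eqref{eq:fox}, $J$ is the transpose of $(t^2f)_Q$, so it has the same singular values as $f_Q$. The last relation in \eqref{eq:presentation} has ten letters other than $x$. Each contributes an isometric embedding to $E$, so $\|E\|\le10$.

Put $Z=C_1(Y_K)/\partial_2C_2(Y_K)$ and $\Lambda=\ZZ^Q\cap\ker J$. Let $W$ be the image of $E\Lambda$ in $Z$. There is an exact sequence
\[
 0\longrightarrow Z/W\longrightarrow C_1(X_K)/\partial_2C_2(X_K)\longrightarrow\coker J\longrightarrow0.
\]
The middle group has the same torsion as $H_1(X_K;\ZZ)=H_1(K;\ZZ)$. Applying Lemma \ref{lem:lattice} to $J$ on $\ZZ^Q$, we get
\begin{equation}\label{eq:twofactors}
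 |\tors H_1(K;\ZZ)|\le|\tors(Z/W)|\cdot|\tors\coker J|
 \le|\tors(Z/W)|\,\frac{\pdet f_Q}{\vol\Lambda}.
\end{equation}

We need two properties of $Z$. The first is that it is torsion-free. Indeed, the fundamental group of a component of $Y_K$ has finite index in $F(a,b)\times\ZZ$. It is thus the product of a free group and $\ZZ$, so $H_1(Y_K;\ZZ)$ is torsion-free.

The second is that $\operatorname{Hom}(Z,\QQ)$, the space of rational $1$-cocycles on $Y_K$, is spanned by cocycles with values in $\{0,\pm1\}$. The cocycle condition reads
\begin{equation}\label{eq:cocycle}
 \xi(q,t)+\xi(qt,s)=\xi(q,s)+\xi(qs,t),\qquad q\in Q,\ s\in\{a,b\}.
\end{equation}
Summing over a coset $q\langle t\rangle$ shows that $\xi$ has the same sum around all cycles of $t$-edges in a given component. The indicator of the $t$-edges of a component is a cocycle. Subtracting multiples of these indicators makes all the sums zero. Subtracting a combination of coboundaries of vertices then makes $\xi$ vanish on every $t$-edge. By \eqref{eq:cocycle}, what remains is a combination of indicators of the sets $\{(qt^j,s):j\in\ZZ\}$, each of which is a cocycle. This proves the second property.

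Let $k$ be the rank of $W$, so $k\le\dim\ker f_Q\le n$. Choose $k$ cocycles with values in $\{0,\pm1\}$ that together define a map $\Xi:Z\to\ZZ^k$ injective on $W$. Because $Z$ is torsion-free, $\Xi$ is also injective on the group $\overline W$ of elements that have a nonzero multiple in $W$. Hence
\[
 \tors(Z/W)=\overline W/W\quad\text{embeds in the finite group}\quad\ZZ^k/\Xi E\Lambda.
\]
As a matrix on $C_1(Y_K)$, the map $\Xi$ has at most $3n^2$ entries, each of modulus at most one. So $\|\Xi E\|\le10\sqrt3\,n\le18n$. Lemma \ref{lem:lattice}, applied to $\Xi E$ on $\Lambda$, gives
\[
 |\tors(Z/W)|\le(18n)^k\vol\Lambda.
\]
Insert this in \eqref{eq:twofactors} and take logarithms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
By Lemma \ref{lem:rho} and the discussion before it, only \eqref{eq:notorsion} remains. Take the chain given by Theorem \ref{thm:main} for $g_1,g_2$. Since $[G:G_i]\to\infty$, equation \eqref{eq:main} shows that both terms of the bound in Lemma \ref{lem:torsbound} tend to zero.
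\end{proof}

\section{Almost nilpotent quotients}\label{sec:nilpotent}

We now prove Proposition \ref{prop:key}. Fix $d\ge2$ and $\pi:F_d\to Q$, and write $qa_j$ for $q\pi(a_j)$.

\subsection{Cancellation with sixth roots of unity}

Let $\mu_6$ be the group of sixth roots of unity, and let $\mathcal O=\ZZ[e^{\pi\mathrm i/3}]$. Note that $|u|^2$ is an integer for every $u\in\mathcal O$.

\begin{lemma}\label{lem:scalar}
Let $u_1,\dots,u_d\in\CC$, and suppose that $m=\max_j|u_j|>0$.
\begin{enumerate}
\item[(i)] There are $\zeta_1,\dots,\zeta_d\in\mu_6$ with $0<|\sum_j\zeta_ju_j|\le m$.
\item[(ii)] If every $u_j$ is nonzero, there are $\zeta_1,\dots,\zeta_d\in\mu_6$ with $|\sum_j\zeta_ju_j|<m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u,w\ne0$ and $\zeta\in\mu_6$, and let $\theta$ be the argument of $-\zeta w/u$. Then
\[
 |u+\zeta w|^2=|u|^2+|w|^2-2|u||w|\cos\theta,
 \qquad |u|^2+|w|^2-|u||w|\le\max(|u|,|w|)^2.
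\]
By choosing $\zeta$ we can place $\theta$ in any half-open interval of length $\pi/3$. The choice $\theta\in(0,\pi/3]$ gives $0<|u+\zeta w|\le\max(|u|,|w|)$. The choice $\theta\in[0,\pi/3)$ gives $|u+\zeta w|<\max(|u|,|w|)$.

For (i), add the nonzero terms one at a time, always making the first choice. For (ii), do the same with $u_1,\dots,u_{d-1}$, and make the second choice when adding $u_d$.
\end{proof}

A \emph{weighting} is a function $\omega:Q\times[d]\to\mu_6$. It defines a matrix $B_\omega$ on $\CC^Q$ by
\[
 (B_\omega v)(q)=\sum_{j=1}^d\omega(q,j)\,v(qa_j).
\]
These matrices preserve $\mathcal O^Q$. The next lemma provides the cut described in the introduction.

\begin{lemma}\label{lem:zero}
There are $T\ge1$ and weightings $\omega^*_1,\dots,\omega^*_T$ with $B_{\omega^*_1}\cdots B_{\omega^*_T}=0$.
\end{lemma}

\begin{proof}
We first show that any nonzero $v\in\mathcal O^Q$ is sent by some product of the $B_\omega$ to a vector of strictly smaller supremum norm. Let $S$ be the support of $v$. Each of the sets $Sa_1^{-1},\dots,Sa_d^{-1}$ has $|S|$ elements. There are two cases.

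If these sets all coincide, then for each $q$ the numbers $v(qa_1),\dots,v(qa_d)$ are all zero or all nonzero. The weights at different $q$ can be chosen separately. So Lemma \ref{lem:scalar}(ii) gives a weighting with $\|B_\omega v\|_\infty<\|v\|_\infty$.

Otherwise, Lemma \ref{lem:scalar}(i) gives a weighting such that $\|B_\omega v\|_\infty\le\|v\|_\infty$ and the support of $B_\omega v$ is exactly $\bigcup_jSa_j^{-1}$. This set has more than $|S|$ elements. Replace $v$ by $B_\omega v$ and repeat. The support can grow fewer than $|Q|$ times, so we eventually reach the first case.

Since $\|v\|_\infty^2$ is a nonnegative integer, it follows that every $v\in\mathcal O^Q$ is annihilated by some product of the $B_\omega$. Now let $\delta_1,\dots,\delta_{|Q|}$ be the standard basis, and suppose that a product $\Pi$ annihilates $\delta_1,\dots,\delta_{i-1}$. Choose a product $\Pi'$ that annihilates $\Pi\delta_i\in\mathcal O^Q$. Then $\Pi'\Pi$ annihilates $\delta_1,\dots,\delta_i$. Induction on $i$ finishes the proof.
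\end{proof}

\subsection{Random weightings as a regular representation}

It remains to realize independent uniform weightings inside a finite group. We use the Magnus embedding \cite{Mag}, with coefficients modulo $6$.

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $T$ be as in Lemma \ref{lem:zero}. For $N\ge1$, put
\[
 P=Q\times\ZZ/(TN),\qquad \bar a_j=(\pi(a_j),1)\in P.
\]
Let $V$ be the free $\ZZ/6$-module with basis $\{e_{p,j}:p\in P,\ j\in[d]\}$, on which $P$ acts by $p\cdot e_{p',j}=e_{pp',j}$. Let $\Gamma_N=V\rtimes P$, with product $(\lambda,p)(\lambda',p')=(\lambda+p\cdot\lambda',pp')$. Writing $1_P$ for the identity of $P$, define
\[
 \psi_N(a_j)=(e_{1_P,j},\bar a_j).
\]
The composition of $\psi_N$ with the projection to $Q$ is $\pi$, so $\ker\psi_N\subseteq\ker\pi$. Also
\[
 \log|\Gamma_N|=d|Q|TN\log6+\log(|Q|TN)\le CN
\]
for a constant $C$ independent of $N$.

For each character $\chi$ of $V$, let $\mathcal H_\chi\subset\CC^{\Gamma_N}$ be the space of functions $(\lambda,p)\mapsto\chi(\lambda)v(p)$, where $v\in\CC^P$. These spaces have dimension $|P|$, and $\CC^{\Gamma_N}$ is their orthogonal direct sum. Since
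\[
 (\lambda,p)\,\psi_N(a_j)=(\lambda+e_{p,j},\ p\bar a_j),
\]
each $\mathcal H_\chi$ is invariant, and $a_j$ acts on it by
\[
 (a_jv)(p)=\chi(e_{p,j})\,v(p\bar a_j).
\]
For $s\in\ZZ/(TN)$, write $v_s=v(\cdot,s)\in\CC^Q$, and define a weighting by $\omega_s(q,j)=\chi(e_{(q,s),j})$. Let $M_\chi$ be the action of $a_1+\dots+a_d$ on $\mathcal H_\chi$. Then $(M_\chi v)_s=B_{\omega_s}v_{s+1}$, and therefore
\begin{equation}\label{eq:power}
 (M_\chi^{\,\ell}v)_s=B_{\omega_s}B_{\omega_{s+1}}\cdots B_{\omega_{s+\ell-1}}v_{s+\ell}.
\end{equation}

Call $\chi$ \emph{good} if, for some $0\le i<N$,
\[
 (\omega_{iT+1},\dots,\omega_{iT+T})=(\omega^*_1,\dots,\omega^*_T).
\]
For a uniformly random $\chi$, the values $\chi(e_{p,j})$ are independent and uniform in $\mu_6$. The $N$ blocks are disjoint, so the proportion of characters that are not good is
\[
 \bigl(1-6^{-d|Q|T}\bigr)^N=e^{-cN},
\]
where $c>0$ does not depend on $N$.

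Suppose that $\chi$ is good, and take $\ell=2TN$ in \eqref{eq:power}. For every $s$, the product contains $B_{\omega^*_1}\cdots B_{\omega^*_T}=0$ as a block of consecutive factors. Thus $M_\chi$ is nilpotent and $\det(I-zM_\chi)=1$. So on $\mathcal H_\chi$ the operator $f_z$ is invertible, and the product of its singular values is $1$.

The remaining spaces $\mathcal H_\chi$ have total dimension $e^{-cN}|\Gamma_N|$. Their sum contains the kernel of $f_z$, and every singular value on it is at most $1+d|z|$. This proves \eqref{eq:key}.
\end{proof}

\begin{rmk}
For $d=2$, the graphs in Corollary \ref{cor:graphs} can be taken nonsingular. Suppose that $Q$ is a $2$-group, so that $a_1+a_2$ is nilpotent in $\mathbb F_2[Q]$. Given $v\in\ZZ^Q$, choose weights $\pm1$ with $(B_\omega v)(q)=|v(qa_1)|-|v(qa_2)|$. This step does not increase $\|v\|_\infty$, and modulo $2$ it is the action of $a_1+a_2$. After finitely many steps all entries are even. Halving and repeating leads to the zero vector, so Lemma \ref{lem:zero} holds with weights $\pm1$.

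Now replace $\ZZ/6$ by $\ZZ/2$, and take $T$ and $N$ to be powers of $2$, padding the zero product if necessary. Then $\Gamma_N$ is a $2$-group. Run the proof of Theorem \ref{thm:main} over the normal subgroups of $F_2$ of $2$-power index, whose intersection is trivial. In each resulting quotient, $1+a_1+a_2$ is unipotent modulo $2$. We obtain cubic graphs with girth tending to infinity whose determinants are odd and of size $e^{o(n_i)}$.
\end{rmk}

\appendix
\section{Deferred proof}\label{sec:deferred}

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
In a basis of $\Lambda$, the map $B$ has an integer matrix. Hence $\Lambda_0=\Lambda\cap\ker B$ spans $\ker B$. The orthogonal projection of $\Lambda$ to the complement of $\ker B$ in $\RR\Lambda$ is then a lattice of covolume $\vol\Lambda/\vol\Lambda_0$. On that complement, $B$ multiplies volumes by $\pdet B$. Therefore
\[
 \vol(B\Lambda)=\pdet B\cdot\frac{\vol\Lambda}{\vol\Lambda_0}.
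\]
Let $\Lambda_1$ be the intersection of $\ZZ^m$ with the real span of $B\Lambda$. Then $\tors(\ZZ^m/B\Lambda)=\Lambda_1/B\Lambda$, and the order of this group is $\vol(B\Lambda)/\vol\Lambda_1\le\vol(B\Lambda)$.
\end{proof}

\end{document}
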